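\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigproposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\abs}[1]{|#1|}
\newcommand{\set}[1]{\left\{#1\right\}}

\begin{document}
\title[The systole controls the Gutt--Hutchings capacities]{The systole of a convex body controls all of its Gutt--Hutchings capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, among convex bodies in $\R^{2n}$ with a given systole, the ball minimizes every Gutt--Hutchings capacity $c_k$ up to a factor of $10$. The factor is independent of $n$, of $k$, and of the coefficient field. With integer coefficients it tends to $1$ as $k\to\infty$, so the ball has the smallest possible value of $\liminf c_k/k$. We also show that $c_{n+1}>c_1$ for every convex body, with no assumption on its boundary. The main step is a dimension-free symplectic isoperimetric inequality for loops without low Fourier modes.
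\end{abstract}
\maketitle

\section{Introduction}

The \emph{systole} $c$ of a convex body $\Omega\subset\R^{2n}$ is the least action of a generalized closed characteristic on $\partial\Omega$. The strong Viterbo conjecture predicted that $\Omega$ contains a symplectic ball $B(a)$ of every capacity $a<c$. This is false \cite{HKO}. Its asymptotic version asks only for a ball of capacity $c/C$, with $C$ independent of the dimension; see \cite{GO}. Such a ball would force the Gutt--Hutchings capacities \cite{GH} of $\Omega$ to grow at a definite rate. We prove this consequence for all convex bodies:

\begin{theorem}\label{theorem:main}
Let $\Omega\subset\R^{2n}$ be a convex body with systole $c$. For every $k\ge1$, the rational Gutt--Hutchings capacities satisfy:
\[
c_k(\Omega)\ge\frac{1}{10}\Big\lceil\frac kn\Big\rceil c=\frac1{10}\,c_k(B(c)).
\]
More generally, $c^{\K}_k(\Omega)\ge c^{\K}_k(B(c))/10$ for every coefficient field $\K$.
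\end{theorem}

So no Gutt--Hutchings capacity can disprove the asymptotic conjecture. The only earlier bound for general convex bodies that we know of comes from John's theorem. It gives an ellipsoid $E$, centred at a suitable origin, with $E\subset\Omega\subset2nE$, and hence the same inequality with $4n^2$ in place of $10$. Any argument using an inscribed ellipsoid must lose a factor of order at least $n$; see Example \ref{example:simplex}.

The growth rate of $c_k$ is of interest for Reeb chords. Cant \cite{Cant} shows that an aspherical Legendrian in $\partial\Omega$ bounds a chord of length at most $\liminf c_k(\Omega)/k$. He conjectures that this number is less than $c$ when $\Omega$ is uniformly convex and $n>1$. For tori and other aspherical Lagrangians, the same number bounds the Lagrangian capacity of \cite{CM}; see \cite{Pereira,FL}. Theorem \ref{theorem:main} locates the other end of its range:

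\begin{corollary}\label{corollary:rate}
Every convex body $\Omega\subset\R^{2n}$ with systole $c$ satisfies:
\[
\liminf_{k\to\infty}\frac{c_k(\Omega)}{k}\ge\frac{c}{10n}.
\]
For the ball $B(c)$ the limit is $c/n$.\hfill$\square$
\end{corollary}

With other coefficients the factor $10$ can be removed. Write $c_k^R$ for the capacities with coefficients in a commutative ring $R$ (see \S\ref{sec:appendix}).

\begin{theorem}\label{theorem:prime}
Let $\Omega\subset\R^{2n}$ be a convex body with systole $c$, and let $p$ be prime. Then:
\[
c_k^{\F_p}(\Omega)=pc\quad\text{for every }k>n(p-1).
\]
\end{theorem}

The range of $k$ is optimal, since $c_k^{\F_p}(B(c))=\min\set{\lceil k/n\rceil,p}\,c$. \c{C}ineli, Ginzburg and G\"urel showed that the capacities are bounded in positive characteristic, computed them for irrational ellipsoids, and asked how much of this behaviour persists; see \cite[\S1]{Deutsch} for an account. Deutsch \cite[\S1]{Deutsch} computed them for convex toric domains. Theorem \ref{theorem:prime} applies to every convex body, and it identifies when the sequence must have become constant.

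\begin{corollary}\label{corollary:integral}
If $\Omega\subset\R^{2n}$ is a convex body with systole $c$, then $c_k^{\Z}(\Omega)\ge c_k^{\Z}(B(c))$ whenever $\lceil k/n\rceil$ is prime. Moreover:
\[
\liminf_{k\to\infty}\frac{c^{\Z}_k(\Omega)}{k}\ge\frac cn,
\]
with equality for the ball.
\end{corollary}
\begin{proof}
Reducing coefficients gives $c_k^{\Z}\ge c_k^{\F_p}$. By Theorem \ref{theorem:prime}, $c_k^{\Z}(\Omega)\ge pc$ for each prime $p\le\lceil k/n\rceil$. We have $c_k^{\Z}(B(c))=\lceil k/n\rceil c$, and the ratio of consecutive primes tends to $1$.
\end{proof}

Our last result concerns the start of the sequence.

\begin{theorem}\label{theorem:gap}
For every convex body $\Omega\subset\R^{2n}$ and every non-zero commutative ring $R$, we have $c^R_{n+1}(\Omega)>c^R_1(\Omega)$.
\end{theorem}

The number of indices $k$ with $c_k=c_1$ is the \emph{systolic $S^1$-index} of Matijevi\'c \cite{Mat2}, who uses it to define non-smooth Zoll bodies. Theorem \ref{theorem:gap} says that this index is at most $n$, which is its value for the ball. For smooth uniformly convex domains the statement is known \cite{GGM}. For general convex bodies \cite{Mat2} gives a polynomial bound in $n$; John's theorem gives $4n^3$.

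\begin{remark}
We do not prove the asymptotic Viterbo conjecture itself, as no symplectic embedding is constructed here. Nor do we obtain the sharp constant with rational coefficients.
\end{remark}

To conclude this section, we show that Theorem \ref{theorem:main} cannot be proved by placing a linear symplectic ball inside $\Omega$.

\begin{example}\label{example:simplex}
Let $N=2n+1$. Consider the skew form on $\R^N$ with $\omega(e_i,e_{i+1})=1$ for $i\in\Z/N$, and with non-adjacent basis vectors orthogonal. As $N$ is odd, its kernel is spanned by $\sum e_i$. The quotient is a symplectic vector space of dimension $2n$, spanned by the images $v_i$ of the $e_i$. Let $\Omega$ be the simplex $\set{z:\omega(z,v_i)\le1/N\text{ for all }i}$.

Suppose that $\Omega$ contains an affine symplectic image, centred at $z_0$, of a ball of radius $r$. The numbers $s_i=1/N-\omega(z_0,v_i)$ add up to $1$, and:
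\[
1=\omega(v_i,v_{i+1})\le s_is_{i+1}/r^2.
\]
Some $s_is_{i+1}$ is at most $1/N^2$, so the ball has capacity at most $\pi/N^2$.

On the other hand, write the velocity of a loop as $\sum\lambda_i(t)v_i$ with $\min_i\lambda_i(t)=0$. In the notation of \S\ref{sec:outline}, each $\int\lambda_i$ equals the length $\ell$ of the loop, and its area is at most $N\ell^2/2$. By Proposition \ref{prop:clarke} below, $c\ge1/(2N)$. So inscribed ellipsoids have systole at most $2\pi c/N$.
\end{example}

\subsection{Outline of proof}\label{sec:outline}

Identify $\R^{2n}$ with $\C^n$, so that $\omega(a,b)=\mathrm{Im}\sum\bar a_ib_i$, and translate $\Omega$ so that $0$ is an interior point. The function:
\[
h(v)=\max_{z\in\Omega}\omega(z,v)
\]
is sublinear and positive away from $0$. In general $h(v)\ne h(-v)$. For a loop $\zeta\in H^1(\R/\Z,\C^n)$ define its area, length and energy:
\[
A(\zeta)=\frac12\int_0^1\omega(\zeta,\dot\zeta)\,dt,\qquad
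\ell(\zeta)=\int_0^1h(\dot\zeta)\,dt,\qquad
E(\zeta)=\frac14\int_0^1h(\dot\zeta)^2\,dt.
\]
All three are unchanged by translating $\zeta$. Let $\Lambda$ be the space of loops with mean zero and $A=1$, and let $\Lambda^{<L}\subset\Lambda$ be the subset where $E<L$. The circle $S^1=\R/\Z$ acts on these spaces by shifting time.

The first input is Clarke's dual action principle:

\begin{bigproposition}[{\cite{Clarke}; see also \cite[\S2.3]{HK}}]\label{prop:clarke}
The systole $c$ is the minimum of $E$ on $\Lambda$. Equivalently, $4c$ is the least value of $\ell^2/A$ among loops of positive area. In particular, every loop satisfies:
\begin{equation}\label{eq:isoperimetric}
A(\zeta)\le\frac{\ell(\zeta)^2}{4c}.
\end{equation}
\hfill$\square$
\end{bigproposition}

The two formulations agree because $A$ and $\ell$ do not depend on the parametrization, and $\ell^2\le4E$ with equality at constant speed.

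The second input is the description of $c_k^R$ by the equivariant homology of $\Lambda^{<L}$ \cite{Mat1,Deutsch}. We recall it in \S\ref{sec:appendix}, and deduce the following Borsuk--Ulam principle. Let $\C_w$ be the one-dimensional representation of weight $w$.

\begin{bigproposition}\label{prop:borsuk}
Let $G=S^1$ and let $R$ be a non-zero commutative ring, or let $G=\Z/p\subset S^1$ and $R=\F_p$. Let $w_1,\dots,w_d$ be integers which are invertible in $R$. Suppose that there is a continuous $G$-equivariant map:
\[
\Lambda^{<L}\to(\C_{w_1}\oplus\dots\oplus\C_{w_d})\setminus\set0.
\]
Then $c^R_{d+1}(\Omega)\ge L$.
\end{bigproposition}

So we need a small number of equivariant linear conditions on a loop which force an improvement of \eqref{eq:isoperimetric}. Write $\zeta(t)=\sum\zeta_je^{2\pi ijt}$. The key result is:

\begin{theorem}\label{theorem:isoperimetric}
Let $m\ge1$ be an integer. If $\zeta_j=0$ for $0<\abs j<m$, then:
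\[
A(\zeta)\le\frac{3+\sqrt3}{m}\cdot\frac{E(\zeta)}{c}.
\]
\end{theorem}

For a ball this holds with $1$ in place of $3+\sqrt3$, by Parseval's identity. For a general body, the natural idea is to cut $\zeta$ into arcs of duration about $1/m$, close each arc by a chord, and apply \eqref{eq:isoperimetric}. There are two difficulties.

First, the chord runs backwards. Since $h$ is not symmetric, it can be longer than the arc by a factor comparable to $n$. We use the missing Fourier modes to write the reversed chord as a \emph{non-negative} combination of nearby velocities of $\zeta$.

Second, the areas of the closed-up arcs do not add up to $A(\zeta)$. We average over the duration of the arcs, with a non-negative weight that cancels the error exactly.

Theorem \ref{theorem:prime} replaces the Fourier conditions by the condition that $\zeta$ return to its starting point at the times $j/p$. Theorem \ref{theorem:gap} rests on the fact that a minimizer of $E$ has $\zeta_1\ne0$.

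\subsection{Further questions}

Corollary \ref{corollary:integral} suggests that one consequence of the strong Viterbo conjecture survives its counterexample.

\begin{conjecture}
Every convex body $\Omega\subset\R^{2n}$ with systole $c$ satisfies $\liminf c_k(\Omega)/k\ge c/n$ with rational coefficients.
\end{conjecture}

\begin{question}
Is $c^{\Z}_k(\Omega)\ge c^{\Z}_k(B(c))$ also true when $\lceil k/n\rceil$ is composite? The proof of Theorem \ref{theorem:prime} breaks down there, because $(m-1)!$ is not invertible modulo a composite number $m$.
\end{question}

\section{Proofs}

It remains to prove:
\begin{itemize}
\item Theorem \ref{theorem:isoperimetric}, using Proposition \ref{prop:clarke};
\item Theorems \ref{theorem:prime}, \ref{theorem:main} and \ref{theorem:gap}, in that order;
\item Proposition \ref{prop:borsuk}, which is deferred to the appendix \S\ref{sec:appendix}.
\end{itemize}

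\subsection{Proof of Theorem \ref{theorem:isoperimetric}}

Regard $\zeta$ as a $1$-periodic function on $\R$, and put $v=\dot\zeta$. By hypothesis $v$ has no Fourier modes with $\abs j<m$. This includes the mode $j=0$, because $\zeta$ is a loop.

For $\theta\in\R$ and $\delta>0$, let $\zeta_{\theta,\delta}$ be the loop which follows $\zeta$ from time $\theta$ to time $\theta+\delta$ and then returns along a straight segment. We allow $\delta>1$. Define the mean area:
\[
a(\delta)=\int_0^1A(\zeta_{\theta,\delta})\,d\theta.
\]
We compute $a(\delta)$ exactly, then bound it from above, and finally compare the two.

\begin{lemma}\label{lemma:formula}
For every $\delta>0$:
\[
a(\delta)=\delta A(\zeta)-\frac12\sum_{\abs j\ge m}\abs{\zeta_j}^2\sin(2\pi j\delta).
\]
\end{lemma}
\begin{proof}
Compute the area with the origin at $\zeta(\theta)$, so that the segment contributes nothing:
\begin{align*}
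A(\zeta_{\theta,\delta})&=\frac12\int_\theta^{\theta+\delta}\omega(\zeta(t)-\zeta(\theta),v(t))\,dt\\
&=\frac12\int_\theta^{\theta+\delta}\omega(\zeta,v)\,dt-\frac12\omega(\zeta(\theta),\zeta(\theta+\delta)).
\end{align*}
The first term has mean $\delta A(\zeta)$. By Parseval's identity, $\omega(\zeta(\theta),\zeta(\theta+\delta))$ has mean $\mathrm{Im}\sum\abs{\zeta_j}^2e^{2\pi ij\delta}$. The terms with $\abs j<m$ vanish.
\end{proof}

\begin{lemma}\label{lemma:bound}
For every $\delta>0$:
\[
a(\delta)\le\Big(\delta+\frac1m\Big)^2\frac{E(\zeta)}{c}.
\]
\end{lemma}
\begin{proof}
Let $\chi$ be the indicator function of $[0,\delta]$. We use Selberg's majorant (see \cite{Vaaler} or \cite[Chapter 1]{Montgomery}). This is a continuous function $F:\R\to\R$ with $F(t)=O(t^{-2})$ at infinity such that:
\[
F\ge\chi,\qquad\int_\R F=\delta+\frac1m,\qquad\int_\R F(t)e^{-2\pi i\xi t}\,dt=0\quad\text{for }\abs\xi\ge m.
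\]
By Poisson summation, $\sum_{l\in\Z}F(t+l)$ is a trigonometric polynomial of degree less than $m$. Hence:
\[
\int_\R F(t-\theta)\,v(t)\,dt=0\quad\text{for every }\theta.
\]
Subtracting $\int\chi(t-\theta)v(t)\,dt=\zeta(\theta+\delta)-\zeta(\theta)$, we find that the closing segment is:
\[
\zeta(\theta)-\zeta(\theta+\delta)=\int_\R(F-\chi)(t-\theta)\,v(t)\,dt.
\]
The weight $F-\chi$ is non-negative and $h$ is sublinear. So the segment has length at most $\int(F-\chi)(t-\theta)\,h(v(t))\,dt$. Adding the length of the arc gives:
\[
\ell(\zeta_{\theta,\delta})\le\int_\R F(t-\theta)\,h(v(t))\,dt.
\]
By \eqref{eq:isoperimetric} and the Cauchy--Schwarz inequality:
\[
A(\zeta_{\theta,\delta})\le\frac1{4c}\Big(\delta+\frac1m\Big)\int_\R F(s)\,h(v(s+\theta))^2\,ds.
\]
Integrating over $\theta\in[0,1]$ proves the lemma.
\end{proof}

The weight used to average over $\delta$ is built from the odd function:
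\[
q(x)=\frac{\sin\pi x}{1-x^2}.
\]

\begin{lemma}\label{lemma:weight}
The function $\rho(x)=q(x)^2/x$ is non-negative on $(0,\infty)$, and:
\begin{enumerate}
\item $\int_0^\infty\rho(x)\sin(2\pi\xi x)\,dx=0$ whenever $\abs\xi\ge1$;
\item $\int_0^\infty(x+1)^2\rho(x)\,dx\le(3+\sqrt3)\int_0^\infty x\rho(x)\,dx$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\rho$ is entire of exponential type $2\pi$, and is $O(\abs x^{-5})$ on $\R$. By the Paley--Wiener theorem, its Fourier transform is supported in $[-1,1]$. The transform is continuous, so it vanishes at $\pm1$ as well. Since $\rho$ is odd, this proves (1).

Each of the functions $q$, $xq$ and $q/x$ is entire of exponential type $\pi$ and square-integrable on $\R$. Such a function $f$ satisfies $\int_\R\abs f^2=\sum_{l\in\Z}\abs{f(l)}^2$. Now $q(\pm1)=\pm\pi/2$, and $q$ vanishes at all other integers, while $q/x$ equals $\pi$ at $0$. Therefore:
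\[
\int_\R q^2=\frac{\pi^2}2,\qquad\int_\R x^2q^2=\frac{\pi^2}2,\qquad\int_\R\frac{q^2}{x^2}=\frac{3\pi^2}2.
\]
The integrands are even. Put $I=\int_0^\infty q^2=\int_0^\infty x\rho$. The Cauchy--Schwarz inequality gives $\int_0^\infty xq^2\le I$ and $\int_0^\infty q^2/x\le\sqrt3\,I$. Since:
\[
(x+1)^2\rho=(x+2+1/x)\,q^2,
\]
this proves (2).
\end{proof}

To finish, set $\delta=x/m$ and integrate $a(x/m)$ against $\rho(x)$ over $(0,\infty)$. The series in Lemma \ref{lemma:formula} converges uniformly. Each of its terms integrates to zero, by Lemma \ref{lemma:weight}(1) with $\xi=j/m$. Since $\rho\ge0$, Lemmas \ref{lemma:bound} and \ref{lemma:weight}(2) give:
\[
\frac{A(\zeta)}m\,I=\int_0^\infty\rho(x)\,a(x/m)\,dx\le\frac{E(\zeta)}{cm^2}\int_0^\infty(x+1)^2\rho(x)\,dx\le\frac{(3+\sqrt3)E(\zeta)}{cm^2}\,I.
\]
Dividing by $I/m$ completes the proof.\hfill$\square$

\subsection{Proof of Theorem \ref{theorem:prime}}

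For the lower bound, define:
\[
D(\zeta)=\Big(\zeta\Big(\frac{j+1}p\Big)-\zeta\Big(\frac jp\Big)\Big)_{j\in\Z/p}.
\]
This lies in the space $V$ of $p$-tuples in $\C^n$ with sum zero. The map $D$ is continuous, and it is equivariant for the subgroup $\Z/p\subset S^1$, which acts on $V$ by cyclic permutation. As a representation, $V$ is the sum of $n$ copies of each of $\C_1,\dots,\C_{p-1}$.

Suppose that $D(\zeta)=0$. Then the restriction $\zeta^{(j)}$ of $\zeta$ to $[j/p,(j+1)/p]$ is a loop for each $j$, and the areas of these loops add up to $A(\zeta)$. By \eqref{eq:isoperimetric} and the Cauchy--Schwarz inequality:
\[
A(\zeta)\le\sum_j\frac{\ell(\zeta^{(j)})^2}{4c}\le\sum_j\frac1{4pc}\int_{j/p}^{(j+1)/p}h(\dot\zeta)^2\,dt=\frac{E(\zeta)}{pc}.
\]
So $D$ has no zero on $\Lambda^{<pc}$. Proposition \ref{prop:borsuk}, with $G=\Z/p$ and $d=n(p-1)$, gives $c_k^{\F_p}(\Omega)\ge pc$ for $k>n(p-1)$.

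For the upper bound, let $\zeta\in\Lambda$ have $E(\zeta)=c$. The loop $t\mapsto p^{-1/2}\zeta(pt)$ lies in $\Lambda$, has energy $pc$, and is fixed by $\Z/p$. For $L>pc$, the natural map $B(\Z/p)\to BS^1$ therefore factors through the Borel construction of $\Lambda^{<L}$. This map is surjective on homology with coefficients in $\F_p$. By \eqref{eq:capacity} below, $c_k^{\F_p}(\Omega)\le pc$ for every $k$.\hfill$\square$

\subsection{Proof of Theorem \ref{theorem:main}}

Put $m=\lceil k/2n\rceil$, so that $2n(m-1)<k$ and $\lceil k/n\rceil\le2m$.

Suppose first that $\K$ has characteristic $0$, or characteristic $p\ge m$. Consider the $S^1$-equivariant map:
\[
\zeta\mapsto(\zeta_j)_{0<\abs j<m}.
\]
Its target has complex dimension $2n(m-1)$. The weights are $\pm1,\dots,\pm(m-1)$, and these are invertible in $\K$. By Theorem \ref{theorem:isoperimetric}, the map has no zero on $\Lambda^{<L}$ for $L=mc/(3+\sqrt3)$. Proposition \ref{prop:borsuk} gives:
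\[
c_k^{\K}(\Omega)\ge\frac{mc}{3+\sqrt3}\ge\frac1{6+2\sqrt3}\Big\lceil\frac kn\Big\rceil c\ge\frac1{10}\Big\lceil\frac kn\Big\rceil c.
\]
By \eqref{eq:ball} below, $\lceil k/n\rceil c\ge c_k^{\K}(B(c))$, with equality in characteristic $0$.

Now suppose that $\K$ has characteristic $p<m$. Then $k>2np$. The capacities over a field depend only on its characteristic, so Theorem \ref{theorem:prime} gives $c_k^{\K}(\Omega)=pc=c_k^{\K}(B(c))$.\hfill$\square$

\subsection{Proof of Theorem \ref{theorem:gap}}

We first show that a minimizer has a non-zero first Fourier mode. Rearranging the velocities of a minimizer is an idea from \cite{HK}.

\begin{lemma}\label{lemma:first-mode}
If $\zeta\in\Lambda$ and $E(\zeta)=c$, then $\abs{\zeta_1}>\abs{\zeta_{-1}}$.
\end{lemma}
\begin{proof}
Define two functions on $(\R/\Z)^3$, with indices taken modulo $3$:
\[
\Delta=\sum_i\omega(\zeta(t_i),\zeta(t_{i+1})),\qquad W=\sum_i\sin2\pi(t_{i+1}-t_i).
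\]
Both change sign when two variables are exchanged.

Suppose that $t_1<t_2<t_3<t_1+1$. The three gaps $\alpha_1,\alpha_2,\alpha_3$ between these times add up to $1$, so:
\[
W=4\sin(\pi\alpha_1)\sin(\pi\alpha_2)\sin(\pi\alpha_3)>0.
\]
Form a new loop by using the velocities on $[t_2,t_3]$ before those on $[t_1,t_2]$. It has the same energy as $\zeta$. From the formula:
\[
A(\zeta)=\frac12\iint_{t_1<s<t<t_1+1}\omega(\dot\zeta(s),\dot\zeta(t))\,ds\,dt,
\]
its area is $1-\omega(\zeta(t_2)-\zeta(t_1),\zeta(t_3)-\zeta(t_2))=1-\Delta$. Every loop has $A\le E/c$, so $\Delta\ge0$.

Thus $W\Delta\ge0$ everywhere. If $W\Delta$ vanished identically, so would $\Delta$. Then $\omega(\zeta(s)-\zeta(0),\zeta(t)-\zeta(0))=0$ for all $s,t$, contradicting $A(\zeta)=1$. Hence $\int W\Delta>0$.

Expand $W\Delta$ into nine terms. In the six terms whose factors involve different pairs of variables, the sine depends on a variable absent from the other factor, so the integral is zero. The remaining three terms give:
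\[
\int W\Delta=3\iint\sin2\pi(t-s)\,\omega(\zeta(s),\zeta(t))\,ds\,dt=\frac32\big(\abs{\zeta_1}^2-\abs{\zeta_{-1}}^2\big).
\]
This proves the lemma.
\end{proof}

Let $L$ be the infimum of $E$ over the loops in $\Lambda$ with $\zeta_1=0$. A minimizing sequence is bounded in $H^1$, since $h(v)\ge\epsilon\abs v$ for some $\epsilon>0$. The functionals $A$ and $\zeta_1$ are weakly continuous, and $E$ is convex and hence weakly lower semicontinuous. So the infimum is attained, and Lemma \ref{lemma:first-mode} gives $L>c$.

The equivariant map $\zeta\mapsto\zeta_1\in\C^n$ has all weights equal to $1$, and it has no zero on $\Lambda^{<L}$. By Proposition \ref{prop:borsuk}, $c^R_{n+1}(\Omega)\ge L>c=c_1^R(\Omega)$.\hfill$\square$

\appendix
\section{The capacities of a convex body}\label{sec:appendix}

The goals of this section are to state the description of the capacities used above, and to prove Proposition \ref{prop:borsuk}.

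\subsection{Clarke's model}

Gutt and Hutchings \cite{GH} define $c_k$ using positive $S^1$-equivariant symplectic homology with rational coefficients. The same definition with coefficients in a commutative unital ring $R$ gives $c_k^R$ \cite[\S2.1]{Deutsch}. These numbers are monotone under inclusion and satisfy $c^R_k(r\Omega)=r^2c^R_k(\Omega)$, so they extend continuously to all convex bodies.

Let $u$ generate $H^2(BS^1;\Z)$, and let $\beta_j\in H_{2j}(BS^1;R)$ be dual to $u^j$. The result we use is that, for every convex body:
\begin{equation}\label{eq:capacity}
c_k^R(\Omega)=\inf\set{L:\beta_{k-1}\text{ is in the image of }H^{S^1}_{*}(\Lambda^{<L};R)\to H_*(BS^1;R)}.
\end{equation}
This is due to Matijevi\'c \cite{Mat1} over fields, building on Abbondandolo--Kang \cite{AK}. For arbitrary $R$, and for bodies with corners, see Deutsch \cite{Deutsch}. Their dual functional is our $E$, because the Legendre transform of the squared gauge of $\Omega$ is one quarter of its squared support function.

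Taking $k=1$ in \eqref{eq:capacity} gives $c_1^R=c$. Capping with $u$ shows that $c_k^R$ is non-decreasing in $k$.

For the ball $B(c)$ and $lc<L\le(l+1)c$, the space $\Lambda^{<L}$ is equivariantly homotopy equivalent to the unit sphere in $\C_1^n\oplus\dots\oplus\C_l^n$; see \cite{Deutsch}. This representation has Euler class $(l!)^nu^{nl}$. The Gysin sequence then gives the values quoted in the introduction:
\begin{equation}\label{eq:ball}
c_k^{\Q}(B(c))=c_k^{\Z}(B(c))=\Big\lceil\frac kn\Big\rceil c,\qquad
c_k^{\F_p}(B(c))=\min\set{\Big\lceil\frac kn\Big\rceil,p}\,c.
\end{equation}

\subsection{Proof of Proposition \ref{prop:borsuk}}

Put $Y=\Lambda^{<L}$, and let $Y_G$ denote the Borel construction. The equivariant map is a nowhere vanishing section of the vector bundle over $Y_G$ associated to $\C_{w_1}\oplus\dots\oplus\C_{w_d}$. The Euler class $\pm w_1\cdots w_d\,u^d$ of this bundle therefore vanishes. The $w_i$ are invertible, so $u^d=0$ in $H^*(Y_G;R)$.

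If $G=\Z/p$, then $Y_G$ is, up to homotopy, the circle bundle over $Y_{S^1}$ with Euler class $pu$. This class is zero with coefficients in $\F_p$. By the Gysin sequence, $H^*(Y_{S^1};\F_p)\to H^*(Y_G;\F_p)$ is injective.

In both cases, then, $u^d=0$ in $H^*(Y_{S^1};R)$. Since $\langle u^d,\beta_d\rangle=1$, the class $\beta_d$ is not in the image of $H^{S^1}_*(\Lambda^{<L};R)$. The same holds at every lower level, so \eqref{eq:capacity} gives $c_{d+1}^R(\Omega)\ge L$.\hfill$\square$

\end{document}
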